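\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{bthm}{Background Theorem}
\newtheorem*{mainest}{Main Estimate}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Counting pseudo-Anosov maps of small dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count pseudo-Anosov maps when the genus is allowed to vary. Farb, Leininger and Margalit proved that the maps of normalized entropy at most $P$ have finitely many punctured mapping tori. We show that the number of these manifolds is $P^{\Theta(P)}$, where the earlier upper bounds were doubly exponential. We then determine, up to a constant factor independent of $g$ and $L$, the logarithm of the number of closed Teichm\"uller geodesics of length at most $L$ in the moduli space of genus $g$.
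\end{abstract}

\maketitle

A pseudo-Anosov map $\phi$ of an oriented surface $S$ has a dilatation $\lambda=\lambda(\phi)>1$. When $S$ is closed of genus $g\ge2$, the conjugacy classes of such maps are the closed Teichm\"uller geodesics in moduli space, and $\log\lambda$ is the length. We write $N(g,L)$ for the number of conjugacy classes with $\log\lambda\le L$. One can also sort maps by their mapping tori. Let $S$ be any surface of finite type, remove the singular points of the invariant foliations to get a surface $S^\circ$, and let $M^\circ_\phi$ be the mapping torus of $\phi$ on $S^\circ$. The \emph{normalized entropy} of $\phi$ is
$$P(\phi)=|\chi(S^\circ)|\log\lambda(\phi).$$
We write $T(P)$ for the number of homeomorphism types of manifolds $M^\circ_\phi$ with $P(\phi)\le P$, all surfaces taken together. This paper solves the problem of finding the order of growth of $\log T$ and of $\log N$, with the genus not held fixed.

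We begin with what was known. Arnoux and Yoccoz \cite{AY} and Ivanov \cite{Iv} showed that $N(g,L)$ is finite. Penner \cite{Pe} showed that the shortest closed geodesic has length comparable to $1/g$. Following work of Veech \cite{Ve}, Eskin and Mirzakhani \cite{EM} proved that
$$N(g,L)\sim \frac{e^{(6g-6)L}}{(6g-6)L}$$
as $L\to\infty$ with $g$ fixed. At the opposite end, Leininger and Margalit \cite{LM} fixed $P$ and bounded $N(g,P/g)$ above and below by polynomials in $g$, whose degrees tend to infinity with $P$. Neither result covers the range in between, which contains the basic case of bounded dilatation and large genus.

The finiteness of $T(P)$ is the universal finiteness theorem of Farb, Leininger and Margalit \cite{FLM}. (They normalize by $|\chi(S)|$, which changes $P$ by a factor of at most $3$.) Agol \cite{Ag} introduced a canonical triangulation of $M^\circ_\phi$ that leads to explicit bounds; see also Agol and Tsang \cite{AT}. Tsang \cite{Ts} showed that it has at most $\frac12e^{2P}$ tetrahedra. Counting triangulations of that size gives $T(P)\le\exp(O(Pe^{2P}))$, and we know of no better bound in the literature. Kojima and McShane \cite{KM} and Brock and Bromberg \cite{BB} bounded the hyperbolic volume linearly in $P$, but a bound on volume leaves room for infinitely many manifolds.

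Our first theorem gives the true size of the finite list.

\begin{theorem}\label{thm:T}
There are constants $c,C>0$ such that, for all sufficiently large $P$,
$$P^{cP}\le T(P)\le P^{CP}.$$
The lower bound holds already for maps of closed surfaces.
\end{theorem}

A better bound on the number of tetrahedra could not prove this. Twisting $k$ times along a curve can cost only about $\log k$ in entropy while adding about $k$ tetrahedra, so the triangulations really can be exponentially large. What we show is that they have short descriptions. Outside of $O(P)$ places, the tetrahedra fit together like the squares of a grid. The grid is made of $O(P)$ strips, and the product of the lengths of the strips is at most $e^{O(P)}$. The only superexponential cost is that of saying which strip is attached to which.

The same structure, together with a volume comparison in the space of weights on a train track, lets us count closed geodesics.

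\begin{theorem}\label{thm:N}
There is a constant $L_0$ such that, for all $g\ge2$ and all $L\ge L_0/g$,
$$\log N(g,L)\asymp gL+\min(1,L)\,g\log g .$$
Moreover, there is a constant $C$ such that, for all $g\ge 2$ and $L>0$,
\begin{equation*}
N(g,L)\le \big(g(1+L)\big)^{Cg}\,e^{(6g-6)L}.
\end{equation*}
\end{theorem}

By Penner's theorem, the condition $L\ge L_0/g$ excludes only lengths within a constant factor of the shortest one. As an example, for large $g$ there are $g^{\Theta(g)}$ conjugacy classes of dilatation at most $2$. Thus the Eskin--Mirzakhani formula is too small by a superexponential factor as long as $L$ is fixed. Taking $L=P/g$, we see that the degrees in the theorem of Leininger and Margalit can be taken proportional to $P$. For fixed $P$, a linear upper bound on the degree can also be extracted from \cite{FLM} and \cite{KM}. Theorem~\ref{thm:N} allows $P$ to grow with $g$ at any rate.

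Several of our tools come from elsewhere. The sum of the logarithms of weights serves as a potential in the algorithms of Agol, Hass and Thurston \cite{AHT} and of Erickson and Nayyeri \cite{EN}. The squares of our grid are sectors of the stable branched surface of Agol's triangulation, as described in \cite{LMT}. Counting covers that come from a free quotient is the method of Burger, Gelander, Lubotzky and Mozes \cite{BGLM}. Small dilatations were obtained from fibered cones by McMullen \cite{Mc}, and a genus two surface is used to adjust the genus of the fiber in \cite{ALM}.

Some natural questions remain. We do not determine the best constants, and we do not know whether $\log T(P)/(P\log P)$ converges. Nor do we prove a lower bound matching the exponent $6g-6$ uniformly in the genus. Is $\log N(g,L)$ asymptotic to $(6g-6)L$ whenever $L/\log g\to\infty$?

\vskip5pt
Section 1 recalls splitting sequences and proves the basic inequality. Section 2 counts mapping tori and proves Theorem~\ref{thm:T}. Section 3 counts closed geodesics and proves Theorem~\ref{thm:N}.\\

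\noindent{\bf Notation:} Mapping classes preserve orientation. The letters $c$ and $C$ stand for positive constants, which may change from line to line and never depend on $g$, $L$ or $P$. We write $A\asymp B$ if $cB\le A\le CB$.

\section{Splitting sequences}

All our train tracks are trivalent; see \cite{PH} for background. At each switch there is one large half-branch and there are two small ones. The small ones form a cusp, and we use the word \emph{cusp} for the switch as well. Looking from the cusp towards the large half-branch, we have a left and a right small half-branch. Their weights are the \emph{gaps} of the cusp. The switch condition says that the weight of the large half-branch is the sum of the gaps.

A branch is large if both of its halves are. Suppose that a large branch joins cusps $u$ and $v$, with left gaps $x_u,x_v$ and right gaps $y_u,y_v$. Then $x_u+y_u=x_v+y_v$. If
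$$z=y_u-x_v=y_v-x_u$$
is positive, splitting the branch has the following effect.
\begin{enumerate}
\item The large branch disappears. A new branch of weight $z$ appears, and its halves are the right small half-branches of $u$ and $v$.
\item The old right half-branch of each of the two cusps becomes the large half-branch of the other.
\item Nothing else changes.
\end{enumerate}
We say that this split has the \emph{color} right. If $z<0$, the same description holds with left and right exchanged. We only consider splits with $z\ne0$.

So we can follow each cusp through a sequence of splits, and its half-branches and gaps change only at the splits in which it takes part. Two different large branches have no cusp in common, and splits with no common cusp commute.

\begin{bthm}[Agol {\cite[Sections 3 and 4]{Ag}}]\label{bt:agol}
Let $\phi$ be pseudo-Anosov. There are train tracks with positive weights $(\tau_0,w_0),\dots,(\tau_m,w_m)$ on $S^\circ$, each obtained from the previous one by a split, such that
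$$(\tau_m,w_m)=(\phi(\tau_0),\lambda^{-1}\phi_*w_0).$$
Each component of $S^\circ\setminus\tau_i$ is a once-punctured disk, with one cusp for each prong of the invariant foliation at the puncture. Each $\tau_i$ is dual to an ideal triangulation of $S^\circ$. Layering one tetrahedron for each split, and gluing the ends by $\phi$, gives an ideal triangulation of $M^\circ_\phi$.
\end{bthm}

Each $\tau_i$ is a trivalent spine of $S^\circ$, so it has $n=2|\chi(S^\circ)|$ cusps. Using $\phi$, we extend the sequence to all $i\in\Z$. The weights tend to zero as $i\to\infty$, so every cusp takes part in infinitely many splits of each color.

A \emph{passage} is a split together with one of its two cusps. Let $J$ be the finite set of passages modulo the action of $\phi$. For $j\in J$, let $\sigma j$ be the next passage of the same cusp, and let $\iota j$ be the other passage of the same split. Then $\sigma$ is a permutation of $J$, each of whose cycles contains both colors. The map $\iota$ is an involution that preserves color.

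\begin{lemma}\label{lem:data}
The colored set $J$ and the permutations $\sigma,\iota$ determine $M^\circ_\phi$. The group generated by $\sigma$ and $\iota$ is transitive on $J$.
\end{lemma}

\begin{proof}
There is one tetrahedron for each pair $\{j,\iota j\}$. The passage $j$ picks out a lower face and an upper face of it, dual to its cusp before and after the split. The sides of these faces are labeled large, left and right. By the splitting rule, the color determines the positions of the labeled faces in the tetrahedron. The upper face of $j$ is glued to the lower face of $\sigma j$, respecting labels. This recovers the triangulation. Transitivity holds because the manifold is connected.
\end{proof}

A \emph{run} is a maximal segment of a cycle of $\sigma$ on which the color is constant. The next lemma is the only place where we estimate anything about the weights.

\begin{lemma}\label{lem:runs}
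Suppose that $P(\phi)\le P$. Then there are at most $6P$ runs, and
$$\sum_{\text{runs }R}\log|R|\le 8P.$$
At every cusp of every track in the sequence, the ratio of the two gaps lies between $e^{-4P}$ and $e^{4P}$.
\end{lemma}

\begin{proof}
Just after a passage $j$, its cusp has one gap $k(j)$ that was left unchanged and one new gap $z(j)=z(\iota j)$. Put
$$\rho(j)=k(j)/z(j),\qquad \eps(j)=\log(1+\rho(j)).$$
These are invariant under scaling, so they are defined on $J$. The gap that changes at $j$ goes from $z(j)+k(\iota j)$ to $z(j)$, so its logarithm drops by $\eps(\iota j)$. Over one period, the product of all $2n$ gaps is divided by $\lambda^{2n}$. Therefore
\begin{equation}\label{eq:total}
\sum_{j\in J}\eps(j)=2n\log\lambda\le 4P.
\end{equation}

If $\sigma j$ has the same color as $j$, then $k(\sigma j)=k(j)$ and $z(\sigma j)<z(j)$. If it has the other color, then $k(\sigma j)=z(j)$ and $z(\sigma j)<k(j)$. Hence
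\begin{equation}\label{eq:rho}
\rho(\sigma j)>\rho(j)\ \text{ within a run},\qquad \rho(\sigma j)>1/\rho(j)\ \text{ from one run to the next}.
\end{equation}

For a run $R$, let $E(R)$ be the sum of $\eps$ over $R$, and let $R^-$ be the preceding run. Let $j$ be the first passage of $R$ and $j^-$ the last passage of $R^-$. Since $(1+t)(1+1/t)\ge4$ for $t>0$, \eqref{eq:rho} gives
$$E(R)+E(R^-)\ge\eps(j)+\eps(j^-)>\log4.$$
Summing over $R$ and using \eqref{eq:total}, we find at most $8P/\log4<6P$ runs.

Next, $\eps$ increases along $R$, and
$$\eps(j)\ge\frac{1}{1+1/\rho(j)}>\frac1{1+\rho(j^-)}\ge e^{-E(R^-)}.$$
Thus $|R|\le E(R)e^{E(R^-)}$, and so $\log|R|\le E(R)+E(R^-)$. Summing over $R$ gives the second claim.

Finally, \eqref{eq:total} shows that $\rho\le e^{4P}$ everywhere. Then \eqref{eq:rho} shows that $\rho\ge e^{-4P}$ everywhere.
\end{proof}

\section{The punctured mapping tori}

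In this section we prove Theorem~\ref{thm:T}. By Lemma~\ref{lem:data}, the upper bound is a matter of describing $\sigma$ and $\iota$ economically. Lemma~\ref{lem:runs} already describes $\sigma$. The involution $\iota$ could a priori be any matching of exponentially many passages, and we will show that it is very constrained. The lower bound comes from finite covers of one manifold.

We will use the following standard facts here and in the next section.

\begin{bthm}[Thurston \cite{ThN,ThH}]\label{bt:thurston}
Let $F$ be a connected surface of finite type with $\chi(F)<0$. The mapping torus $M$ of a map of $F$ is hyperbolic of finite volume if and only if the map is isotopic to a pseudo-Anosov. In that case, the Thurston norm is a norm on $H^1(M;\mathbb R)$. It takes integer values on integral classes, and the value $|\chi(F')|$ on the class dual to any fiber $F'$.
\end{bthm}

\subsection{Counting triangulations}

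Suppose that $P(\phi)\le P$, where $P\ge2$. Put $\beta=\iota\sigma\iota$. This permutation moves one step along the other cusp of the split, so it plays the role of the second direction of a grid. Call $j\in J$ \emph{good} if $j$, $\sigma j$ and $\sigma\iota j$ have the same color, and \emph{bad} otherwise. A passage $j$ is bad exactly when $j$ or $\iota j$ is the last of its run. So there are at most $12P$ bad passages, and each cycle of $\sigma$ contains one.

\begin{lemma}\label{lem:square}
If $j$ is good, then $\beta\sigma j=\sigma\beta j$.
\end{lemma}

\begin{proof}
We work in the infinite sequence. Let $t$ be the split of $j$, let $u$ and $v$ be the cusps of $j$ and $\iota j$, and let $e$ be the branch created by $t$. Let $t_u$ and $t_v$ be the next splits of $u$ and $v$; they may coincide. Call the other cusp of $t_u$ by the name $v'$, and the other cusp of $t_v$ by the name $u'$.

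Since $t_u$ has the same color as $t$, the splitting rule makes one half of $e$ the large half-branch of $v'$. Likewise, $t_v$ makes the other half of $e$ the large half-branch of $u'$. From then on, $v'$ and $u'$ can only take part in a split of $e$, and $e$ is not large until both $t_u$ and $t_v$ have occurred. So the next split of $v'$ after $t_u$ and the next split of $u'$ after $t_v$ are the same, namely the split of $e$. Its two passages are $\sigma\iota\sigma j$ and $\sigma\iota\sigma\iota j$. They are exchanged by $\iota$, which is the claim.
\end{proof}

Cut the cycles of $\sigma$ just after every bad passage. This divides $J$ into $s\le12P$ segments, which we call \emph{strips}. Each strip lies in a run. By Lemma~\ref{lem:square}, $\beta$ carries each strip onto a segment of a cycle of $\sigma$, preserving the order.

\begin{lemma}\label{lem:strips}
The lengths of the strips satisfy $\sum_I\log|I|\le21P$.
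\end{lemma}

\begin{proof}
Let $j$ be the last passage of a strip $I$ with $|I|\ge2$. If $j$ ends a run $R$, then $|I|\le|R|$, and each run occurs at most once in this way.

Otherwise $\iota j$ ends a run. Then $\beta j$ has the color opposite to that of $I$. The other passages of $I$ are good, so their images under $\beta$ have the color of $I$. Hence $\beta(I\setminus\{j\})$ is a final segment of a run $R$, and $|I|\le2|R|$. The passage following $R$ is $\beta j$, so again each run occurs at most once.

By Lemma~\ref{lem:runs}, the sum is at most $8P+8P+6P\log2\le21P$.
\end{proof}

\begin{mainest}
For $P\ge2$, we have $T(P)\le P^{CP}$.
\end{mainest}

\begin{proof}
We count the possible data in Lemma~\ref{lem:data}. First we choose $s\le 12P$ and the lengths $\ell_1,\dots,\ell_s$ of the strips. By Lemma~\ref{lem:strips} their product is at most $e^{21P}$. So for each $s$, the number of choices is at most
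$$\sum_{\ell_1,\dots,\ell_s\ge1}\frac{e^{42P}}{(\ell_1\cdots\ell_s)^2}\le e^{CP}.$$
There are $2^s$ ways to color the strips. There are at most $s!$ ways to say which strip follows which, and this determines $\sigma$. Note that $|J|$, and also the product of the lengths of the cycles of $\sigma$, are at most $\prod(1+\ell_i)\le e^{CP}$.

Next we choose $\beta$. The images of the strips partition the cycles of $\sigma$ into segments. On each cycle, we choose a point at which one of these segments begins, in at most $e^{CP}$ ways altogether. Then we list the strips in the order in which their images occur, going around the cycles one after another from the chosen points. There are at most $s!$ lists. Since the lengths are known, this determines $\beta$.

Finally we choose one value $\iota j_0$, in at most $|J|$ ways. Once $\iota j$ is known, so are $\iota(\sigma j)=\beta(\iota j)$ and $\iota(\iota j)=j$. By transitivity, all of $\iota$ is determined.

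The total is at most $e^{CP}(\lfloor12P\rfloor!)^2\le P^{CP}$.
\end{proof}

The grid also bounds the homology, which we will need in Section 3.

\begin{lemma}\label{lem:betti}
If $P(\phi)\le P$, then $b_1(M^\circ_\phi)\le12P+2$.
\end{lemma}

\begin{proof}
Let $Y$ be the complex with vertex set $J$, with edges from $j$ to $\sigma j$ and from $j$ to $\beta j$, and with a square for each good $j$, attached according to Lemma~\ref{lem:square}. Send these two edges to the edges dual to the upper faces of $j$ and of $\iota j$. This makes the $1$-skeleton of $Y$ a double cover of the dual graph of the triangulation. The boundary of a square goes to the loop around the edge dual to the branch $e$ of Lemma~\ref{lem:square}. So the map extends to a map $Y\to M^\circ_\phi$, which is onto on rational $H_1$.

The edge from $j$ to $\beta j$ occurs only in the squares of $j$ and of $\sigma^{-1}j$, and with opposite signs. Hence the coefficients of a $2$-cycle are constant along the cycles of $\sigma$, where we give bad passages the coefficient zero. It follows that $H_2(Y)=0$. Since $\chi(Y)=-s$ and $Y$ has at most two components, $b_1(Y)\le s+2$.
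\end{proof}

\subsection{Counting covers}

We now build a manifold that will serve for the lower bounds in both theorems. We use a theorem of Fathi \cite{Fa}: if the orbit of a simple closed curve $\delta$ under a mapping class $f$ fills a closed surface, then $T_\delta^kf$ is pseudo-Anosov for all but finitely many $k$. Here $T_\delta$ is the Dehn twist.

\begin{lemma}\label{lem:base}
There is a closed hyperbolic $3$-manifold $M$ that fibers over the circle with fiber of genus $4$, and that contains disjoint closed connected oriented surfaces $\Sigma_1,\Sigma_2$ with the following properties.
\begin{enumerate}
\item The complement of $\Sigma_1\cup\Sigma_2$ is connected, and it contains a loop of degree one over the circle.
\item The Euler class of the plane field tangent to the fibers takes the value $-2$ on each $\Sigma_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be a four-holed sphere with boundary curves $\gamma_1,\gamma_1',\gamma_2,\gamma_2'$. Glue a two-holed torus $Y_i$ along $\gamma_i\cup\gamma_i'$ for $i=1,2$, to get a closed surface $S$ of genus $4$. Orient the curves so that $\partial Y_i=\gamma_i'-\gamma_i$. The surfaces $X=S\setminus(\gamma_1\cup\gamma_2)$ and $X'=S\setminus(\gamma_1'\cup\gamma_2')$ are connected. So some diffeomorphism $f$ of $S$ takes each $\gamma_i$ to $\gamma_i'$ as oriented curves.

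We claim that there is a curve $\delta\subset X'$ such that $\delta$ and $f^{-1}\delta$ fill $S$. Take curves $\delta_k\subset X'$ whose Hausdorff limit contains a minimal lamination $\Lambda'$ filling $X'$, and put $\Lambda=f^{-1}\Lambda'$. If the claim fails, there are curves disjoint from both $\delta_k$ and $f^{-1}\delta_k$. A minimal sublamination of a limit of these curves crosses neither $\Lambda'$ nor $\Lambda$. It is therefore one of $\Lambda',\gamma_1',\gamma_2'$, and also one of $\Lambda,\gamma_1,\gamma_2$. This is impossible, because the four curves are distinct and $\gamma_1$ crosses $\Lambda'$ but not $\Lambda$.

By Fathi's theorem, some diffeomorphism $\psi=T_\delta^kf$ is isotopic to a pseudo-Anosov. It still takes $\gamma_i$ to $\gamma_i'$. Put
$$M=S\times[0,1]/(x,1)\sim(\psi x,0),\qquad \Sigma_i=(Y_i\times\{0\})\cup(\gamma_i\times[0,1]).$$
The $\Sigma_i$ are disjoint closed orientable surfaces, and we orient them as we do the $Y_i$. Their complement is the union of $X\times(0,1)$ and the interior of $Q\times\{0\}$, which gives (1). Over the annulus $\gamma_i\times[0,1]$, the tangent to $\gamma_i$ is a nowhere vanishing section of the plane field. So the Euler number on $\Sigma_i$ is $\chi(Y_i)=-2$.
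\end{proof}

Collapsing the complement of product neighborhoods of $\Sigma_1$ and $\Sigma_2$ gives a surjection from $\pi_1M$ to the free group $F_2$. The group $F_2$ has at least $d!$ subgroups of index $d$. Indeed, there are $(d-1)!\,d!$ actions on $d$ labeled points in which the first generator is a $d$-cycle, and each subgroup accounts for $(d-1)!$ transitive actions. We call the corresponding covers of $M$ \emph{graph covers}. A graph cover of degree $d$ consists of $d$ copies of $M\setminus(\Sigma_1\cup\Sigma_2)$, glued along $2d$ lifts of the $\Sigma_i$ in the pattern of a connected graph.

The next lemma says that few of these covers can be homeomorphic to one another.

\begin{lemma}\label{lem:rigid}
Let $\Gamma$ be the fundamental group of an orientable hyperbolic $3$-manifold of finite volume. There is a constant $C=C(\Gamma)$ with the following property. If $H$ has index $d$ in $\Gamma$, then up to conjugation in $\Gamma$ there are at most $e^{Cd}$ isomorphisms from $H$ onto subgroups of index $d$.
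\end{lemma}

\begin{proof}
By Mostow--Prasad rigidity, each such isomorphism is conjugation by an isometry $h$ of $\mathbb H^3$. Fix loxodromic elements $a,b\in\Gamma$ with no common fixed point, and a point $o$ on the axis of $a$. Choose $1\le i,j\le d$ with $a^i,b^j\in H$.

The axis of $ha^ih^{-1}$ projects to a closed geodesic of length at most $Cd$ in $\mathbb H^3/\Gamma$, and all closed geodesics meet a fixed compact set. So after composing $h$ with an element of $\Gamma$, we may assume that $h$ moves $o$ by at most $Cd$. Then the elements $ha^ih^{-1}$ and $hb^jh^{-1}$ of $\Gamma$ move $o$ by at most $Cd$, and there are at most $e^{Cd}$ possibilities for them. They determine $h$ on four points of the sphere at infinity, which leaves at most two possibilities for $h$.
\end{proof}

Let $\phi_0$ be the pseudo-Anosov monodromy of $M$. In a graph cover of degree $d$, the loop of Lemma~\ref{lem:base}(1) lifts to a loop. So the lifted fibration has connected fiber, and its monodromy is a lift of $\phi_0$. This lift has normalized entropy $dP(\phi_0)$, and its punctured mapping torus is a cover of $M^\circ_{\phi_0}$ of degree $d$. Different graph covers give different subgroups of $\pi_1M^\circ_{\phi_0}$, and each of these subgroups has at most $d$ conjugates. By Lemma~\ref{lem:rigid},
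$$T(dP(\phi_0))\ge \frac{d!}{d\,e^{Cd}}.$$
Taking $d=\lfloor P/P(\phi_0)\rfloor$ gives $T(P)\ge P^{cP}$ for large $P$. With the Main Estimate, this proves Theorem~\ref{thm:T}.

\section{Closed geodesics in moduli space}

We turn to Theorem~\ref{thm:N}. From now on $S$ is closed of genus $g\ge2$. An invariant foliation has at most $4g-4$ singular points. So if $\log\lambda\le L$, then
$$n\le12g-12\qquad\text{and}\qquad P(\phi)\le 6gL.$$

The plan is as follows. For $L\le1$, we count mapping tori and then their fibrations; this is Section 3.1. For larger $L$ that method loses a logarithm, because it forgets that all the tetrahedra are layered on one surface. In Section 3.2 we instead fix the initial train track, and attach to each map a set of weights of definite volume. The lower bounds are in Section 3.3.

\subsection{Counting fibrations}

\begin{proposition}\label{prop:short}
If $1/g\le L\le1$, then $N(g,L)\le g^{CgL}$.
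\end{proposition}

\begin{proof}
The manifold $M^\circ_\phi$ and the class of the fibration in $H^1(M^\circ_\phi;\Z)$ determine $\phi$ up to conjugation by a homeomorphism, which may reverse orientation. So they determine at most two conjugacy classes. By the Main Estimate, there are at most $T(6gL)\le g^{CgL}$ choices for the manifold.

The class has Thurston norm at most $6g$. Two different integral classes of norm at most $6g$ cannot be congruent modulo $12g+1$, since a nonzero integral class has norm at least $1$. By Lemma~\ref{lem:betti}, there are at most $(12g+1)^{72gL+2}\le g^{CgL}$ choices for the class.
\end{proof}

\subsection{Trimmed splitting sequences}

A long run can extend over many periods, and it would be too expensive to record where each period begins and ends inside each run. We avoid this by choosing the period with some care.

Consider a finite sequence of splits, and suppose that each cusp has been given an \emph{initial color}. A passage is a \emph{turn} if its color differs from that of the previous passage of its cusp, or from the initial color if there is no previous passage. We order the splits by the partial order generated by the relation ``comes earlier and shares a cusp''. The sequence is \emph{trimmed} if every maximal split contains a turn.

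\begin{lemma}\label{lem:trim}
The sequence in Background Theorem~\ref{bt:agol} can be chosen to be trimmed, where the initial colors are those of the preceding passages in its periodic extension.
\end{lemma}

\begin{proof}
Start with any periodic sequence, with splits indexed by $\Z$. Let $K$ be the smallest downward closed set of splits that contains all splits of index $\le0$ having a turn. It contains no split of positive index. Every cusp has a turn of index $\le 0$, so $K$ contains all splits of sufficiently negative index. Also $K\subset\phi K$, and hence $\phi K\setminus K$ contains exactly one split from each orbit of $\phi$.

Since incomparable splits commute, we can perform the splits of $K$ first and then those of $\phi K\setminus K$. The latter form a period, leading from a weighted track $(\tau,w)$ to $(\phi(\tau),\lambda^{-1}\phi_*w)$. Every split of $\phi K\setminus K$ is equal to or below a split of $\phi K$ that has a turn. That split is not in $K$, because $K$ is downward closed. So the period is trimmed.
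\end{proof}

\begin{lemma}\label{lem:unique}
Suppose that two trimmed sequences start from the same weighted track with the same initial colors, and that each cusp has the same number of turns in both. Then they end at the same track, up to an isotopy that matches corresponding cusps.
\end{lemma}

\begin{proof}
The color of a split is determined by the weights, and any two splits that are available at the same time commute. By induction on their lengths, the two sequences can therefore be extended to sequences that differ only by interchanging consecutive splits with no common cusp. Such interchanges affect neither the partial order nor the turns.

Thus our two sequences are downward closed subsets of one partially ordered set. Let $t_u$ be the number of turns of the cusp $u$. Being trimmed, each sequence is the smallest downward closed set that contains the first $t_u$ turns of every cusp $u$. So they consist of the same splits.
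\end{proof}

\begin{proposition}\label{prop:long}
For all $L>0$, we have $N(g,L)\le(g(1+L))^{Cg}e^{(6g-6)L}$.
\end{proposition}

\begin{proof}
Put $P=6gL$. For each conjugacy class, choose a representative $\phi$ and a trimmed period starting at $(\tau,w)$. Scale $w$ so that its largest entry is $1$, and number the cusps. We record the following data.
\begin{enumerate}
\item The number $n$, and the pairing of the $3n$ labeled half-branches into branches.
\item The initial color of each cusp, and its number of turns in the period.
\item The permutation that says to which cusp of the final track $\phi$ sends each cusp of $\tau$.
\item For each branch $e$, the power of two $\bar w_e$ with $\bar w_e\le w_e<2\bar w_e$.
\end{enumerate}
There are at most $g^{Cg}$ choices for (1) and (3). A turn is the first passage of a run, so by Lemma~\ref{lem:runs} there are at most $(12P+2)^n$ choices for (2). By the same lemma, the three weights at any cusp are within a factor $2e^{4P}$ of each other. As $\tau$ is connected, all weights lie between $(2e^{4P})^{-n}$ and $1$, so each $\bar w_e$ has at most $Cn(1+P)$ possible values. Altogether there are at most $(g(1+L))^{Cg}$ possibilities for the data.

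Now fix the data. The complementary regions of $\tau$ in $S$ are disks, so (1) determines the pair $(S,\tau)$ up to homeomorphism. After conjugating, we may assume that all our maps have the same $\tau$.

Let $W$ be the space of real solutions of the switch conditions of $\tau$, and let $D=\dim W$. These conditions have rank $n$ if $\tau$ is not orientable, and rank $n-1$ if it is \cite[Section 2.1]{PH}. In the first case $D=n/2\le6g-6$. In the second case every singular point has at least four prongs, and $D=n/2+1\le4g-3\le6g-6$.

When we undo a split, every old weight is a sum of new weights, and we get a bijection between the integer solutions of the two sets of switch conditions. So if we apply $\phi_*$ and then undo the whole period, we get a linear map $A_\phi\colon W\to W$ that preserves volume and preserves coordinatewise inequalities. It satisfies $A_\phi w=\lambda w$. If $v\in W$ is positive, then the period of $\phi$ is also a splitting sequence for the weighted track $(\tau,A_\phi v)$.

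Define
$$Z=\{v\in W: |v_e|\le\bar w_e\text{ for all }e\},\qquad U_\phi=\lambda^{-1}A_\phi\big(w+\tfrac12Z\big).$$
Here $w$ and $\lambda$ depend on $\phi$, but $Z$ depends only on the data. The points of $w+\frac12Z$ are positive and at most $\frac32w$. So the same is true of the points of $U_\phi$, and
$$U_\phi\subset3Z,\qquad \Vol U_\phi=(2\lambda)^{-D}\Vol Z.$$

Suppose that $U_\phi$ and $U_{\phi'}$ have a point $v$ in common. Then the periods of $\phi$ and $\phi'$ are both trimmed splitting sequences for $(\tau,v)$. By (2) and Lemma~\ref{lem:unique}, they end at the same track. By (3), the maps $\phi$ and $\phi'$ agree on $\tau$ up to isotopy, so they are equal. Hence the sets $U_\phi$ are disjoint, and there are at most $(6e^L)^{6g-6}$ of them. Multiplying by the number of choices for the data proves the proposition.
\end{proof}

For $L\ge1$, Proposition~\ref{prop:long} gives $\log N(g,L)\le C(gL+g\log g)$. Together with Proposition~\ref{prop:short}, this proves the upper bounds in Theorem~\ref{thm:N}, provided that $L_0\ge1$.

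\subsection{Constructing closed geodesics}

We give one construction for each of the two terms in Theorem~\ref{thm:N}. The first uses fibrations of graph covers.

\begin{proposition}\label{prop:covers}
There are constants $g_0,K,C_1$ such that, if $g\ge g_0$ and $2\le d\le g/K$ is an integer, then
$$N(g,C_1d/g)\ge g^{d/4}.$$
\end{proposition}

\begin{proof}
Let $M$ be as in Lemma~\ref{lem:base}, with the closed form $dt$ and the suspension vector field $\partial_t$. Choose closed $1$-forms dual to $\Sigma_1$ and $\Sigma_2$, supported in disjoint product neighborhoods.

Let $M'$ be a graph cover of degree $d$. Choose a spanning tree of its graph, and let $\Sigma'_0,\dots,\Sigma'_d$ be the lifted surfaces corresponding to the other $d+1$ edges. Let $\omega_0,\dots,\omega_d$ be the lifted forms dual to them. For integers $k\ge1$ and $m_0,\dots,m_d$, put
$$\eta=k\,dt+\sum_{i=0}^dm_i\omega_i.$$
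The $\omega_i$ have disjoint supports. So there is a constant $a>0$, depending only on the choices made in $M$, such that $\eta(\partial_t)\ge k/2$ whenever all $|m_i|\le ak$. We assume this, and we take $m_0=1$.

The form $\eta$ is closed and nowhere zero, with integer periods, so it defines a fibration over the circle. Its period on a lift of the loop in Lemma~\ref{lem:base}(1) is $k$. On a loop that crosses $\Sigma_0'$ once and misses the other $\Sigma_i'$, its period is $\pm1$ modulo $k$. So its class is primitive, and the fiber $F$ is connected. Similar loops show that, for fixed $k$, different vectors $(m_i)$ give different classes.

The plane fields $\ker\eta$ and $\ker dt$ are both transverse to $\partial_t$, so they have the same Euler class. By Lemma~\ref{lem:base}(2),
\begin{equation}\label{eq:genus}
\chi(F)=-6kd-2\sum_{i=0}^dm_i.
\end{equation}

The monodromy is the first return map of the flow of $\partial_t$ to $F$, and its class is pseudo-Anosov because $M'$ is hyperbolic. In a metric lifted from $M$, the flow expands lengths by at most $e^{Ct}$ in time $t$, where $C$ does not depend on the cover. The $q$-th return takes time at most $2q/k$. So the $q$-th iterate of the monodromy expands lengths by at most $e^{2Cq/k}$, times a factor independent of $q$. It follows that $\log\lambda\le2C/k$.

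We now arrange for $F$ to have genus $g$. Let $k=\lfloor(g-1)/(3d)\rfloor$. If $K$ is large, then $k\ge g/(4d)$ and $ak\ge7$. In particular $\log\lambda\le C_1d/g$. By \eqref{eq:genus}, we need
$$m_1+\dots+m_d=g-2-3kd,$$
and the right side lies between $-1$ and $3d$. So there is a solution with all $|m_i|\le3$. We get further solutions by adding $(l,-l)$, with $|l|\le ak-3$, independently on $\lfloor d/2\rfloor$ disjoint pairs of coordinates. There are at least $ak$ choices for each $l$. This gives at least
$$d!\,\Big(\frac{ag}{4d}\Big)^{\lfloor d/2\rfloor}\ge e^{-Cd}g^{d/3}$$
pairs consisting of a subgroup of index $d$ in $\pi_1M$ and a fibered class of genus $g$.

If two pairs have conjugate monodromies, there is an isomorphism between the subgroups that matches the classes. A pair has at most $d$ conjugates under $\pi_1M$. So by Lemma~\ref{lem:rigid}, each conjugacy class of monodromies comes from at most $de^{Cd}$ pairs. We obtain at least $e^{-Cd}g^{d/3}$ conjugacy classes, and this exceeds $g^{d/4}$ when $g$ is large.
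\end{proof}

The second construction uses large twists on a fixed set of curves. We distinguish the resulting maps by their action on homology, using the count from Friedland's work on inverse eigenvalue problems \cite{Fr}.

\begin{proposition}\label{prop:twists}
If $L\ge2\log g+6$, then $N(g,L)\ge e^{gL/2}$.
\end{proposition}

\begin{proof}
Let $a_1,b_1,\dots,a_g,b_g$ be a chain of curves on $S$, in which consecutive curves meet once and the others are disjoint. They fill $S$ and form a basis of homology. Orient them so that the matrix $\Omega$ of intersection numbers $a_i\cdot b_j$ has entries $0$ and $1$. It is bidiagonal with ones on the diagonal. So $B=\Omega\Omega^T$ is positive definite, with norm at most $4$.

For integers $1\le m_i\le r$, let $\Delta$ be the diagonal matrix with entries $m_i$, and put
$$\phi=\prod_iT_{a_i}^{m_i}\prod_jT_{b_j}^{-1}.$$
By Thurston's construction \cite{ThB}, $\phi$ is pseudo-Anosov, and $\lambda+\lambda^{-1}-2$ is the largest eigenvalue of $\Delta B$. Hence $\lambda\le2+4r$. The action on homology is
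$$\begin{pmatrix}I&\Delta\Omega\\0&I\end{pmatrix}\begin{pmatrix}I&0\\\Omega^T&I\end{pmatrix},$$
with characteristic polynomial $\det((t-1)^2I-t\Delta B)$. So the conjugacy class of $\phi$ determines the characteristic polynomial of $\Delta B$. Up to sign, the coefficients of the latter are
$$p_k(m)=\sum_{|E|=k}\det(B_E)\prod_{i\in E}m_i,\qquad k=1,\dots,g,$$
where $B_E$ is the principal submatrix indexed by $E$.

If $m\in\mathbb C^g$ has exactly $k\ge1$ nonzero coordinates, then $p_k(m)\ne0$. So a system of equations prescribing the values of $p_1,\dots,p_g$ has no solutions at infinity. By B\'ezout's theorem it has at most $g!$ solutions. Taking $r=\lfloor(e^L-2)/4\rfloor\ge e^{L-2}$, we get
$$N(g,L)\ge r^g/g!\ge e^{g(L-2-\log g)}\ge e^{gL/2}.\qedhere$$
\end{proof}

It remains to combine the two constructions. We may assume that $g_0\ge2K$. Choose $L_0\ge\max(1,2C_1)$ so large that $L_0/g\ge2\log g+6$ for all $g<g_0$, and let $L\ge L_0/g$.

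If $L\ge2\log g+6$, then $gL$ is the larger of the two terms in Theorem~\ref{thm:N}, and Proposition~\ref{prop:twists} gives the lower bound. Otherwise $g\ge g_0$, and $gL\le C\min(1,L)\,g\log g$. In this case we apply Proposition~\ref{prop:covers} with $d=\lfloor\min(gL/C_1,\,g/K)\rfloor\ge2$, and we get
$$\log N(g,L)\ge\tfrac14d\log g\ge c\min(1,L)\,g\log g.$$
This completes the proof of Theorem~\ref{thm:N}.

\end{document}
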